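\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Inner Amenability and 1-Bounded Entropy]{Inner Amenability and 1-Bounded Entropy: Left and Right Microstates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L54, 46L10, 43A07, 37A20}
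\keywords{1-bounded entropy, inner amenability, relative amenability, measure equivalence}

\begin{abstract}
In this paper, left and right matrix multiplication operators are used to bound the 1-bounded entropy $h$ of tracial von Neumann algebras. We prove that $h(L(G))\leq 0$ for every countable inner amenable group $G$. This removes the finite presentation hypothesis from a recent theorem of Hayes and Kunnawalkam Elayavalli and strengthens its conclusion. In addition, it is shown that $h(P:\fM)\leq h(Q:\fM)$ whenever $P$ is amenable relative to $Q$ inside $\fM$. Moreover, strong 1-boundedness of a group factor is characterized by covering numbers at one fixed scale, and is deduced for every ICC group that is measure equivalent to an inner amenable group.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu's microstate free entropy \cite{V1994} measures how many tuples of matrices imitate a given tuple in a tracial von Neumann algebra. Among its first applications \cite{V1996} was the discovery that factors with property $\Gamma$ or with a Cartan subalgebra have few microstates. Jung \cite{J2007} turned this smallness into an invariant property called strong 1-boundedness. Hayes \cite{H2018} refined it to a number $h(\fM)$, the 1-bounded entropy, which is less than $\infty$ exactly for the strongly 1-bounded algebras.

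The group-theoretic counterpart of property $\Gamma$ is inner amenability. Effros \cite{E1975} showed that an ICC group is inner amenable if its factor has property $\Gamma$, and Vaes \cite{Va2012} showed that the converse fails. This raises the problem of whether every inner amenable group has a strongly 1-bounded von Neumann algebra. Such groups have vanishing first $\ell^2$-Betti number \cite{CSU2016} and fixed price one \cite{T2020}, and they never generate free group factors \cite{DKP2023}. The difficulty is that their almost central vectors may concentrate on projections of tiny trace, which microstates do not see. A theorem of Shlyakhtenko \cite{S2021} covers the finitely presented sofic case, and Hayes and Kunnawalkam Elayavalli \cite{HK2026} recently proved strong 1-boundedness for all finitely presented ICC inner amenable groups. To our knowledge the general case has remained open. We settle it here, in the stronger form $h(L(G))\leq 0$.

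Our method resembles the device by which Charlesworth and Skoufranis \cite{CS2019} defined microstate bi-free entropy. They let matrices act on the Hilbert space $\M_d$ by left and by right multiplication, and obtain volume estimates from the resulting Euclidean geometry. In their setting these operators are evaluated at the identity matrix. We evaluate them at other vectors: the operators are built from one reference microstate, and the vectors from the microstates being counted. Spectral information about a single left-right operator then confines all of these microstates to a small set. Related operators appear in Pisier's work on quantum expanders \cite{Pi2014} and in Hayes' approach to the Peterson--Thom conjecture \cite{H2022}.

Seven sections follow this introduction. Section \ref{sec:Defn} recalls the 1-bounded entropy, and Section \ref{sec:LR} proves three estimates for left-right operators.

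In Section \ref{sec:Rel} it is shown that $h(P:\fM)\leq h(Q:\fM)$ whenever $P$ is amenable relative to $Q$ (Theorem \ref{thm:rel}). We have not found this permanence property in the literature. Unlike those of \cite{H2018}, it involves no normalizing relation between $P$ and $Q$ and no condition on their intersection.

In Section \ref{sec:Inner} the main result is proved (Theorem \ref{thm:inner}): every countable inner amenable group satisfies $h(L(G))\leq 0$. The group need not be finitely generated, sofic, or ICC.

In Section \ref{sec:Scale} we show that the entropy of a group factor is determined, up to a factor of two, by covering numbers at the scale $\frac12$ (Theorem \ref{thm:scale}).

In Section \ref{sec:ME} this is used to prove that every ICC group measure equivalent to an inner amenable group has a strongly 1-bounded factor (Corollary \ref{cor:ME}). Note that inner amenability itself is not invariant under measure equivalence \cite{DTW2020}. Section \ref{sec:Ques} collects some questions that our methods leave open.

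\section{Definition and Basic Properties}
\label{sec:Defn}

Throughout, $(\fM,\tau)$ is a diffuse tracial von Neumann algebra with separable predual, subalgebras are unital, and groups are countably infinite. We write $\M_d$ for the $d\times d$ matrices and $\tau_d$ for their normalized trace. The norms $\norm{\cdot}_1$ and $\norm{\cdot}_2$ on $\fM$ and $\M_d$ are those of the normalized traces. Elements of a group $G$ are identified with the canonical unitaries in $L(G)$.

Let $\A$ be the universal unital C$^*$-algebra generated by self-adjoint elements $t_x$ of norm at most $2$, indexed by the self-adjoint contractions $x\in\fM$. Let $q:\A\to\fM$ be the surjection with $q(t_x)=x$. For each $x\in\fM$ fix a preimage $\tilde x$ of the same norm, unitary whenever $x$ is. This is possible because unitaries in $\fM$ are exponentials. For a representation $\pi$ of $\A$ we abbreviate $\pi(\tilde x)$ to $\pi(x)$.

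\begin{defn}[\cite{H2018}; see also \cite{HJK2025a,HJK2025b}]
For a weak$^*$ neighbourhood $\cO$ of $\tau\circ q$, let $\Gamma_d(\cO)$ be the set of unital $*$-homomorphisms $\pi:\A\to\M_d$ with $\tau_d\circ\pi\in\cO$. For a finite set $F\subseteq\fM$, let
\[
\norm{\pi-\pi'}_F=\max_{x\in F}\norm{\pi(x)-\pi'(x)}_2
\qquad\text{and}\qquad
\rho_F(\pi,\pi')=\min_{U\text{ unitary}}\norm{U\pi U^*-\pi'}_F.
\]
Let $K_{F,\epsilon}(\Omega)$ be the least number of pieces of $\rho_F$-diameter at most $\epsilon$ into which $\Omega$ can be cut. For a von Neumann subalgebra $P\subseteq\fM$, define
\begin{align*}
h_{F,\epsilon}&=\inf_{\cO}\limsup_{d\to\infty}\frac1{d^2}\log K_{F,\epsilon}(\Gamma_d(\cO)),\\
h(P:\fM)&=\sup\{h_{F,\epsilon}\mid F\subseteq P\text{ finite},\ \epsilon>0\}.
\end{align*}
The \emph{1-bounded entropy} of $\fM$ is $h(\fM)=h(\fM:\fM)$.
\end{defn}

\begin{rem}
For $a\in\A$ and $\pi\in\Gamma_d(\cO)$, the quantities $\tau_d(\pi(a))$, $\norm{\pi(a)}_1$, and $\norm{\pi(a)}_2$ tend to the corresponding quantities for $q(a)$ as $\cO$ shrinks, uniformly in $d$ and $\pi$. Thus any finite list of identities or norm estimates in $\fM$ holds for microstates, up to an arbitrarily small error, once $\cO$ is small. We use this constantly. In particular, to compute $h(L(G))$ it suffices to consider finite sets $F\subseteq G$.

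If $\fM$ is not Connes-embeddable then every entropy above is $-\infty$ and our results are trivial. We therefore assume that it is embeddable, in which case $0\leq h_{F,\epsilon}<\infty$.
\end{rem}

We will use the following known facts. The first three are from \cite{H2018} (see also \cite[Section 2]{HJK2025a}), where (3) is a case of the invariance of $h$ under passing to normalizers. The last is the standard uniqueness of approximate embeddings of finite-dimensional algebras.

\begin{prop}
\label{prop:known}
The following hold:
\begin{enumerate}
\item $\fM$ is strongly 1-bounded if and only if $h(\fM)<\infty$. If $\fM$ is amenable, then $h(\fM)\leq0$.
\item If $Q\subseteq\fM$ is diffuse, then $h(Q:\fM)\leq h(Q)$.
\item If $A\subseteq\fM$ is diffuse and abelian, then $h(A'\cap\fM:\fM)\leq0$.
\item Let $\gamma>0$ and let $F$ be a finite subset of a finite-dimensional $*$-subalgebra of $\fM$. For small $\cO$, the set $\Gamma_d(\cO)$ has $\rho_F$-diameter at most $\gamma$. If $F$ consists of projections with sum $1$, then their images under a microstate are also within $\gamma$ in $\norm{\cdot}_2$ of projections with sum $I_d$.
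\end{enumerate}
\end{prop}

Our counting will rest on the usual volume estimate.

\begin{lem}
\label{lem:cut}
Let $(X_\pi)_{\pi\in\Omega}$ be vectors of norm at most one in a complex Hilbert space, all within distance $\delta$ of a subspace $E$ of dimension $n$. For every $\gamma>0$, the set $\Omega$ can be cut into at most $(1+4/\gamma)^{2n}$ pieces on each of which $X_\pi$ varies by at most $2\delta+\gamma$.
\end{lem}
\begin{proof}
A maximal $\frac\gamma2$-separated subset of the unit ball of $E$ has at most $(1+4/\gamma)^{2n}$ points. Assign to $\pi$ a point of this set nearest to the projection of $X_\pi$ onto $E$.
\end{proof}

\section{Left and Right Multiplication Operators}
\label{sec:LR}

Following \cite{CS2019}, for matrices $A$ and $B$ we write $L(A)X=AX$ and $R(B)X=XB$. On the Hilbert space $\M_d$ these operators commute, and
\begin{equation}
\label{eq:trace}
\Tr\big(L(A)R(B)\big)=d^2\,\tau_d(A)\,\tau_d(B).
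\end{equation}
This section gives three ways in which such operators confine matrices to small sets. In the first two, $\fM=L(G)$. The first is a form of the mechanism behind the results on normalizers in \cite{V1996,H2018}.

\begin{lem}
\label{lem:lowrank}
Let $\gamma>0$ and let $(s,t)$ be a random element of $G^2$ taking finitely many values, with $\bP(t=g)\leq\frac1k$ for all $g\in G$. For $\pi\in\Gamma_d(\cO)$, let
\[
T=\bE\big[L(\pi(s))R(\pi(t)^*)\big].
\]
If $\cO$ is small, there is a subspace $E\subseteq\M_d$ of dimension at most $\frac{2d^2}{k\gamma^2}$ such that $\dist(TX,E)\leq\gamma\norm X_2$ for all $X\in\M_d$.
\end{lem}
\begin{proof}
Choose $\cO$ so that $|\tau_d(\pi(g')^*\pi(g))|\leq\frac1k$ for all distinct values $g,g'$ of $t$. If $t'$ is an independent copy of $t$, then \eqref{eq:trace} gives
\[
\frac1{d^2}\Tr(T^*T)\leq\bE\,|\tau_d(\pi(t')^*\pi(t))|\leq\bP(t=t')+\frac1k\leq\frac2k.
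\]
Let $E$ be the spectral subspace of $TT^*$ for $(\gamma^2,\infty)$.
\end{proof}

The second is a matricial version of Popa's spectral gap principle \cite{Po2008}. Let $\lambda$ be the left regular representation. If $G$ is non-amenable, then by applying Kesten's criterion and taking a power we may fix $g_1,\ldots,g_n\in G$, with repetitions allowed, such that $\norm{\frac1n\sum_i\lambda(g_i)}\leq\frac14$. The pointwise triangle inequality for vector-valued functions on $G$ then gives
\begin{equation}
\label{eq:kesten}
\Big\|\frac1n\sum_{i=1}^n\lambda(g_i)\otimes B_i\Big\|\leq\frac14
\end{equation}
for all contractions $B_1,\ldots,B_n$ on any Hilbert space.

\begin{lem}
\label{lem:gap}
Let $G$ and $g_1,\ldots,g_n$ be as above, let $C\subseteq G$ be finite, and let $b_{i,c}\in\M_m$ satisfy $\norm{\sum_{c\in C}\lambda(c)\otimes b_{i,c}}\leq1$ for each $i$. For $\pi\in\Gamma_d(\cO)$ define an operator on $\M_d\otimes\bC^m$ by
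\[
T=\frac1n\sum_{i=1}^n\sum_{c\in C}L(\pi(g_i))R(\pi(c)^*)\otimes b_{i,c}.
\]
Given $\eta>0$, if $\cO$ is small then there is a subspace $E$ of dimension at most $\eta d^2$ such that $\dist(X,E)\leq2\norm{X-TX}$ for all $X\in \M_d\otimes\bC^m$.
\end{lem}
\begin{proof}
Choose $l$ with $2m4^{-l}\leq\eta$. By \eqref{eq:trace}, as $\cO$ shrinks the normalized $*$-moments of $T$ tend to those of $\frac1n\sum_{i,c}\lambda(g_i)\otimes\lambda(c)\otimes b_{i,c}$. This operator has norm at most $\frac14$ by \eqref{eq:kesten}. Hence $\Tr((T^*T)^l)\leq2md^2\,16^{-l}$ for small $\cO$, and so $T$ has at most $\eta d^2$ singular values greater than $\frac12$.

Write $T=T_1+T_2$ where $\norm{T_1}\leq\frac12$ and $T_2$ has rank at most $\eta d^2$. Since
\[
X=(1-T_1)^{-1}(X-TX)+(1-T_1)^{-1}T_2X,
\]
we may take $E$ to be the range of $(1-T_1)^{-1}T_2$.
\end{proof}

For the third estimate the right variable will be Gaussian. We recall the following result.

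\begin{thm}[{\cite[Theorem 3.3]{HT1999}}]
Let $a_1,\ldots,a_r\in\M_D$ satisfy $\sum_s a_s^*a_s\leq1$ and $\sum_s a_sa_s^*\leq1$. Let $W_1,\ldots,W_r$ be independent $N\times N$ matrices whose entries are independent centred complex Gaussians of variance $\frac1N$. If $S=\sum_s a_s\otimes W_s$ and $0\leq t\leq\frac N2$, then $\bE\exp(tS^*S)\leq\exp(4t+4t^2/N)\,1$.
\end{thm}

Taking the trace, applying Jensen's inequality, and setting $t=\frac N2$, we obtain
\begin{equation}
\label{eq:HT}
\bE\norm S^2\leq6+\frac2N\log(DN).
\end{equation}

\begin{lem}
\label{lem:width}
There is a universal constant $c_0$ with the following property. Fix $k,m\geq1$ and let $d$ be sufficiently large. Let $e_1,\ldots,e_k\in\M_d$ be projections with sum $I_d$ and $\tau_d(e_i)\leq\frac2k$, and let $Y=[Y_{ij}]\in\M_k(\M_{md})$ be a contraction. Then for every $\gamma>0$ the set
\[
\cS(Y)=\Big\{\sum_{i,j=1}^ke_iV^*Y_{ij}Ve_j\ \Big|\ V\text{ an }md\times d\text{ matrix with }\Tr(V^*V)\leq2d\Big\}
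\]
is covered by at most $\exp\big(\frac{c_0d^2}{k\gamma^2}\big)$ closed $\norm{\cdot}_2$-balls of radius $\gamma$.
\end{lem}
\begin{proof}
Let $Z\in\M_d$ have independent centred complex Gaussian entries of variance $\frac1d$. On the $md\times d$ matrices, with the Hilbert--Schmidt inner product, consider
\[
T=\sum_{i,j=1}^kL(Y_{ij})R(e_jZ^*e_i).
\]
If $X\in\cS(Y)$ arises from $V$, then $\Tr(Z^*X)=\langle TV,V\rangle$. Therefore $|\tau_d(Z^*X)|\leq2\norm T$.

By unitary invariance we may assume that the $e_i$ are diagonal. Decomposing $V$ into the blocks $Ve_j$ identifies $T$ with the block operator $[Y_{ij}\otimes\overline{e_iZe_j}]_{i,j}$. The matrices $e_iZe_j$ are independent, and have at most $N=\lfloor2d/k\rfloor$ rows and columns. Hence $T$ is distributed as a compression of
\[
\sqrt{\frac Nd}\,\sum_{i,j}(E_{ij}\otimes Y_{ij})\otimes W_{ij},
\]
where the $E_{ij}$ are the matrix units of $\M_k$ and the $W_{ij}$ are independent $N\times N$ Gaussian matrices as above. For $a_{ij}=E_{ij}\otimes Y_{ij}$, the sums $\sum a_{ij}a_{ij}^*$ and $\sum a_{ij}^*a_{ij}$ are the block diagonal parts of $YY^*$ and $Y^*Y$, so both are at most $1$. Thus \eqref{eq:HT} with $D=kmd$ gives $\bE\norm T^2\leq14/k$ for large $d$.

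The centred Gaussian process $X\mapsto\mathrm{Re}\,\tau_d(Z^*X)$ has increments of standard deviation $\norm{X-X'}_2/(\sqrt2\,d)$. Suppose $\cS(Y)$ contains $p$ points at mutual distances greater than $\gamma$. Sudakov's minoration \cite[Theorem 3.18]{LT1991} gives a universal $c>0$ such that
\[
c\,\frac\gamma d\sqrt{\log p}\leq\bE\sup_{X\in\cS(Y)}\mathrm{Re}\,\tau_d(Z^*X)\leq2\sqrt{\frac{14}k}.
\]
A maximal such set of points provides the cover.
\end{proof}

\section{Relative Amenability}
\label{sec:Rel}

Let $P,Q\subseteq\fM$ be von Neumann subalgebras. Recall from \cite{OP2010} that $P$ is \emph{amenable relative to $Q$ inside $\fM$} if the basic construction $\langle\fM,e_Q\rangle$ has a $P$-central state whose restriction to $\fM$ is $\tau$. In this section we prove the following.

\begin{thm}
\label{thm:rel}
If $P$ is diffuse and amenable relative to $Q$ inside $\fM$, then $h(P:\fM)\leq h(Q:\fM)$.
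\end{thm}

For our application to groups the algebra $Q$ must be allowed to vary, so we first prove a more flexible statement.

\begin{prop}
\label{prop:factor}
Let $P\subseteq\fM$ be diffuse and let $\beta\geq0$. Suppose that for every finite $F\subseteq P$ and every $\gamma>0$ there exist a von Neumann subalgebra $Q\subseteq\fM$ with $h(Q:\fM)\leq\beta$, a completely positive contraction $\Phi:\fM\to\M_m(Q)$, and a row $b=(b_1,\ldots,b_m)$ over $\fM$ with $\tau(bb^*)<2$, such that
\[
\norm{x-b\Phi(x)b^*}_1<\gamma\qquad\text{for all }x\in F.
\]
Then $h(P:\fM)\leq\beta$.
\end{prop}
\begin{proof}
Fix a finite set $F$ of contractions in $P$, a number $\gamma>0$, and an integer $k\geq1$. Choose projections $p_1,\ldots,p_k\in P$ of trace $\frac1k$ with sum $1$. Apply the hypothesis to the elements $p_ixp_j$, for $x\in F$, with $\gamma/k^2$ in place of $\gamma$. With $y^x_{ij}=\Phi(p_ixp_j)$ we obtain
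\begin{equation}
\label{eq:approx}
\Big\|x-\sum_{i,j}p_i\,b\,y^x_{ij}\,b^*p_j\Big\|_1<\gamma.
\end{equation}
The matrix $[p_ixp_j]$ has norm $\norm x$, so $y^x=[y^x_{ij}]$ is a contraction in $\M_{km}(Q)$. Lift it to a contraction $\hat y^x\in\M_{km}(\A)$. Let $F'\subseteq Q$ be the finite set of all entries of the $y^x$.

Let $\delta>0$ be small compared with the data chosen so far, and then let $\cO$ be small. Cut $\Gamma_d(\cO)$ into $K_{F',\delta}(\Gamma_d(\cO))$ pieces of $\rho_{F'}$-diameter at most $\delta$. Fix one piece, choose $\pi_0$ in it, and let $Y^x=\pi_0(\hat y^x)$. This is a contraction in $\M_k(\M_{md})$. By Proposition \ref{prop:known}(4) there are projections $e_1,\ldots,e_k$ with sum $I_d$ and $\tau_d(e_i)\leq\frac2k$ such that every $\pi\in\Gamma_d(\cO)$ admits a unitary $U$ with $\norm{U\pi(p_i)U^*-e_i}_2\leq\delta$ for all $i$.

Let $\pi$ belong to our piece. After conjugating $\pi$ we may assume that $\norm{\pi-\pi_0}_{F'}\leq\delta$. For $\delta$ and $\cO$ small enough, \eqref{eq:approx} gives
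\[
\Big\|\pi(x)-\sum_{i,j}\pi(p_i)\pi(b)Y^x_{ij}\pi(b)^*\pi(p_j)\Big\|_1\leq2\gamma\qquad\text{for all }x\in F,
\]
and also $\tau_d(\pi(b)\pi(b)^*)\leq2$. Choose $U$ as above and let $V=\pi(b)^*U^*$. Replacing $U\pi(p_i)U^*$ by $e_i$ shows, again for small $\delta$, that $U\pi(x)U^*$ is within $3\gamma$ of $\cS(Y^x)$ in $\norm{\cdot}_1$.

Cover each $\cS(Y^x)$ using Lemma \ref{lem:width}. Cut our piece further by assigning to $\pi$, for each $x\in F$, a ball containing its approximant in $\cS(Y^x)$. If $\pi$ and $\pi'$ are assigned the same balls, then
\[
\norm{U\pi(x)U^*-U'\pi'(x)U'^*}_1\leq8\gamma.
\]
This difference has operator norm at most $2$, so its $2$-norm is at most $4\sqrt\gamma$. Consequently
\[
h_{F,4\sqrt\gamma}\leq h_{F',\delta}+\frac{c_0|F|}{k\gamma^2}\leq\beta+\frac{c_0|F|}{k\gamma^2}.
\]
Letting $k\to\infty$ completes the proof, since $F$ and $\gamma$ were arbitrary.
\end{proof}

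It remains to extract such factorizations from relative amenability. Factorizations of this kind go back to Anantharaman-Delaroche \cite{AD1995}.

\begin{proof}[Proof of Theorem \ref{thm:rel}]
Let $\Tr$ be the canonical trace on $\langle\fM,e_Q\rangle$, so that $\Tr(xe_Qy)=\tau(xy)$. Fix a finite set $F$ of contractions in $P$ and $\delta>0$. Day's convexity argument turns the central state into normal states that are almost central in norm and whose restrictions to $\fM$ are close to $\tau$ in norm. Taking the square root of a density and using the Powers--St\o rmer inequality gives a unit vector $\xi\in L^2(\langle\fM,e_Q\rangle,\Tr)$ such that
\[
\norm{x\xi-\xi x}_{2,\Tr}\leq\delta
\qquad\text{and}\qquad
|\Tr(\xi^*\xi z)-\tau(z)|\leq\delta\norm z
\]
for all $x\in F$ and $z\in\fM$. By density we may assume that $\xi=a_0e_Qb_0^*$, where $a_0$ and $b_0$ are rows of length $m$ over $\fM$.

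Let $H=E_Q(a_0^*a_0)\in\M_m(Q)$, where $E_Q$ is applied entrywise. For $t>0$ put $a=a_0(H+t)^{-1/2}$ and $b=b_0(H+t)^{1/2}$. As $Q$ commutes with $e_Q$, we have $\xi=ae_Qb^*$. The map $\Phi(x)=E_Q(a^*xa)$ is completely positive and $\Phi(1)=H(H+t)^{-1}\leq1$. Moreover $\tau(bb^*)=1+t\,\tau(b_0b_0^*)<2$ for small $t$.

Finally, $\xi^*x\xi=b\Phi(x)e_Qb^*$. Hence for $x\in F$ and $\norm z\leq1$,
\[
|\tau(b\Phi(x)b^*z)-\tau(xz)|\leq|\Tr(\xi^*(x\xi-\xi x)z)|+|\Tr(\xi^*\xi xz)-\tau(xz)|\leq2\delta.
\]
Thus $\norm{x-b\Phi(x)b^*}_1\leq2\delta$, and Proposition \ref{prop:factor} applies with $\beta=h(Q:\fM)$.
\end{proof}

\begin{cor}
If $\fM$ is amenable relative to a diffuse subalgebra $Q$, then $h(\fM)\leq h(Q)$. In particular, a free group factor is not amenable relative to any strongly 1-bounded subalgebra.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:rel} with Proposition \ref{prop:known}(2), and recall from \cite{J2007} that free group factors are not strongly 1-bounded.
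\end{proof}

\section{Entropy of Inner Amenable Groups}
\label{sec:Inner}

\begin{defn}
A group $G$ is \emph{inner amenable} if there are finitely supported probability measures $\nu_j$ on $G$ such that $\max_x\nu_j(x)\to0$ and $\norm{g\nu_jg^{-1}-\nu_j}_{\ell^1}\to0$ for every $g\in G$.
\end{defn}

By Day's argument this is equivalent to the existence of a conjugation-invariant mean vanishing on finite sets. For ICC groups it is the definition of \cite{E1975}. We can now prove our main result. The division into two cases is inspired by Tucker-Drob's proof that these groups have fixed price one \cite{T2020}.

\begin{thm}
\label{thm:inner}
If $G$ is inner amenable, then $h(L(G))\leq0$. In particular, $L(G)$ is strongly 1-bounded.
\end{thm}
\begin{proof}
Let $\fM=L(G)$ and let $\nu_j$ be as above. Let $I_k\subseteq G^k$ be the set of tuples that generate an infinite subgroup. This set is invariant under simultaneous conjugation.

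\emph{Case 1: for some $k$, the numbers $\nu_j^{\otimes k}(I_k)$ do not tend to $0$.} Along a subsequence, the normalized restrictions of $\nu_j^{\otimes k}$ to $I_k$ are asymptotically invariant under conjugation. Fix a finite set $S\subseteq G$ and $\delta>0$. Both the mass of a measure and its $\ell^1$-defect of invariance add over orbits. Hence some single orbit $G/K$ in $I_k$ carries a finitely supported probability measure $\nu$ with $\norm{g\nu-\nu}_{\ell^1}<\delta$ for all $g\in S$.

The group $K$ is the centralizer of an infinite subgroup of $G$, so $L(K)$ commutes with a diffuse abelian algebra $A\subseteq\fM$. Thus $L(K)\subseteq Q:=A'\cap\fM$, and $h(Q:\fM)\leq0$ by Proposition \ref{prop:known}(3).

Let $r_1K,\ldots,r_mK$ be the support of $\nu$ and let $f=\sqrt\nu\in\ell^2(G/K)$. Define
\[
\Phi(x)=\big[E_{L(K)}(r_s^{-1}xr_t)\big]_{s,t=1}^m
\qquad\text{and}\qquad
b=\big(f(r_1K)r_1,\ldots,f(r_mK)r_m\big).
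\]
Then $\Phi:\fM\to\M_m(Q)$ is unital and completely positive, $\tau(bb^*)=1$, and $b\Phi(g)b^*=\langle gf,f\rangle g$ for all $g\in G$. So $b\Phi(\cdot)b^*$ is a Fourier multiplier whose symbol takes values in $[0,1]$ and exceeds $1-\delta$ on $S$. As $S$ grows and $\delta\to0$, these multipliers converge to the identity pointwise in $\norm{\cdot}_2$. Proposition \ref{prop:factor} now gives $h(\fM)\leq0$.

\emph{Case 2: $\nu_j^{\otimes k}(I_k)\to0$ for every $k$.} Fix a finite set $S\subseteq G$ containing $1$, a number $\gamma>0$, and an integer $k$. Let $x,y\in G^k$ be independent with law $\nu_j^{\otimes k}$. For each $g\in S$, the total variation distance between the law of $(x,gyg^{-1})$ and $\nu_j^{\otimes2k}$ tends to $0$. So for large $j$ we can choose $x$ and $y$, each with $k$ distinct entries, such that
\[
B_g=\langle x,gyg^{-1}\rangle
\]
is finite for every $g\in S$. The finite groups $A_1=\langle x\rangle$ and $A_2=\langle y\rangle$ have order at least $k$, and
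\[
A_1\subseteq B_1\cap B_g,\qquad A_2\subseteq B_1,\qquad gA_2g^{-1}\subseteq B_g.
\]

Let $\cO$ be small, fix $\pi_0\in\Gamma_d(\cO)$, and let $\pi\in\Gamma_d(\cO)$ be arbitrary. By Proposition \ref{prop:known}(4), after conjugating $\pi$ we may assume that $\norm{\pi-\pi_0}_{B_1}\leq\gamma$, and there are unitaries $W_g$ with $\norm{\pi-W_g\pi_0W_g^*}_{B_g}\leq\gamma$ for $g\in S$. We may also assume that $\norm{\pi(g)\pi(a)-\pi(gag^{-1})\pi(g)}_2\leq\gamma$ for $g\in S$ and $a\in A_2$. Writing $V_g=W_g^*\pi(g)$, the inclusions above give
\begin{align*}
\norm{W_g-\pi_0(a)W_g\pi_0(a)^*}_2&\leq2\gamma&&\text{for all }a\in A_1,\\
\norm{V_g-\pi_0(gag^{-1})V_g\pi_0(a)^*}_2&\leq3\gamma&&\text{for all }a\in A_2.
\end{align*}
Average these inequalities over $a$ and apply Lemma \ref{lem:lowrank} to $\pi_0$. Each of $W_g$ and $V_g$ then lies within $4\gamma$ of a subspace of dimension at most $\frac{2d^2}{k\gamma^2}$, and these subspaces do not depend on $\pi$. By Lemma \ref{lem:cut} we can cut $\Gamma_d(\cO)$ so that these $2|S|$ unitaries vary by at most $9\gamma$ on each piece. Since $\pi(g)=W_gV_g$, we obtain
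\[
h_{S,18\gamma}\leq\frac{8|S|}{k\gamma^2}\log\Big(1+\frac4\gamma\Big).
\]
Letting $k\to\infty$ shows that $h_{S,18\gamma}\leq0$. As $S$ and $\gamma$ were arbitrary, $h(\fM)\leq0$.
\end{proof}

\begin{rem}
A tuple of free entropy dimension greater than one generates an algebra that is not strongly 1-bounded \cite{J2007}. Hence no such tuple generates the von Neumann algebra of an inner amenable group. For free group factors this recovers a theorem of \cite{DKP2023}.
\end{rem}

\section{A Characterization of Strong 1-Boundedness}
\label{sec:Scale}

The definition of $h$ involves arbitrarily small scales. In this section we show that, for a group factor, one scale suffices provided that all finite subsets of the group are used.

\begin{thm}
\label{thm:scale}
Let $G$ be an ICC group and let $\beta=\sup\{h_{S,1/2}\mid S\subseteq G\text{ finite}\}$. Then
\[
\beta\leq h(L(G))\leq2\beta.
\]
\end{thm}

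The proof uses the fact that uniformly close microstates are conjugate off a small corner, an idea applied to property (T) in \cite{JS2007,HJK2025a}. The additional point is that the small corner is itself a microstate, which leads to a self-improving inequality.

\begin{lem}
\label{lem:corner}
Let $G$ be ICC, $F\subseteq G$ finite, $\gamma>0$, and $\cO'$ a neighbourhood of $\tau\circ q$. There are a finite set $S\subseteq G$ and a neighbourhood $\cO$ with the following property. If $\pi_0,\pi\in\Gamma_d(\cO)$ and $\rho_S(\pi_0,\pi)\leq\frac12$, then there are a unitary $U$, a projection $e$ of rank $r\leq(\frac14+\gamma)d$, and a unital $*$-homomorphism $\sigma:\A\to e\M_de\cong\M_r$ such that
\begin{enumerate}
\item $\norm{e\pi_0(g)-\pi_0(g)e}_2\leq\gamma$ for all $g\in F$,
\item $\norm{U\pi(g)U^*-(1-e)\pi_0(g)(1-e)-\sigma(g)}_2\leq\gamma$ for all $g\in F$, and
\item $r\leq\gamma^2d$ or $\sigma\in\Gamma_r(\cO')$.
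\end{enumerate}
\end{lem}
\begin{proof}
Suppose not, and choose a counterexample for each pair $\iota=(S,\cO)$. After conjugating, it satisfies $\norm{\pi_\iota-\pi_{0,\iota}}_S\leq\frac12$. Take the tracial ultraproduct along a cofinal ultrafilter on the directed set of pairs. This gives two trace-preserving embeddings $\pi_0,\pi$ of $L(G)$ with $\norm{\pi(g)-\pi_0(g)}_2\leq\frac12$ for all $g\in G$.

Let $T$ be the element of least $2$-norm in the closed convex hull of $\{\pi(g)\pi_0(g)^*\}_{g\in G}$. Then $\pi(x)T=T\pi_0(x)$ for all $x\in L(G)$, and $\norm{T-1}_2\leq\frac12$. Let $v$ be the polar part of $T$ and let $e=1-v^*v$. Then $\tau(e)=\norm{(T-1)e}_2^2\leq\frac14$. Extend $v^*$ to a unitary $U$. The projection $e$ commutes with both $\pi_0$ and $U\pi U^*$, and these embeddings agree on $1-e$. As $L(G)$ is a factor, uniqueness of its trace gives
\begin{equation}
\label{eq:factor}
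\tau(eU\pi(x)U^*)=\tau(e)\tau(x)\qquad\text{for all }x\in L(G).
\end{equation}

Lift $e$ and $U$ to projections $e_\iota$ and unitaries $U_\iota$, and define $\sigma_\iota$ on the generators of $\A$ by $\sigma_\iota(t_x)=e_\iota U_\iota\pi_\iota(t_x)U_\iota^*e_\iota$. The ultraproduct of the $\sigma_\iota$ is $a\mapsto eU\pi(q(a))U^*$, because these two homomorphisms agree on generators. So the rank bound, (1), and (2) hold for almost all $\iota$. If $\tau(e)=0$, the first alternative in (3) holds for almost all $\iota$. Otherwise \eqref{eq:factor} gives the second. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
The first inequality is trivial. For the second we may assume that $\beta<\infty$ and, by Proposition \ref{prop:known}(1), that $G$ is non-amenable. Fix $\epsilon>0$ and a finite set $F\subseteq G$ containing the elements $g_1,\ldots,g_n$ of \eqref{eq:kesten}. Choose $0<\gamma<\frac14$ with
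\[
20\gamma+\big(\tfrac14+\gamma\big)^{1/2}\epsilon\leq\epsilon.
\]
Given $\eta>0$, choose $\cO'$ so that $K_{F,\epsilon}(\Gamma_r(\cO'))\leq\exp((h_{F,\epsilon}+\eta)r^2)$ for all large $r$. Take $S$ and $\cO$ from Lemma \ref{lem:corner}. After shrinking $\cO$, for large $d$ we can cut $\Gamma_d(\cO)$ into at most $\exp((\beta+\eta)d^2)$ pieces of $\rho_S$-diameter at most $\frac12$.

Fix a piece and an element $\pi_0$ of it. Attach to each $\pi$ in the piece the data $U,e,r,\sigma$ of Lemma \ref{lem:corner}, and cut the piece further in three steps.
\begin{itemize}
\item Cut according to the value of $r$. This gives at most $d+1$ pieces.
\item By (1), $e$ is moved by at most $\gamma$ under $\frac1n\sum_iL(\pi_0(g_i))R(\pi_0(g_i)^*)$. For small $\cO$, Lemma \ref{lem:gap} with $m=1$ and Lemma \ref{lem:cut} let us cut into at most $(1+4/\gamma)^{2\eta d^2}$ pieces on which $e$ varies by at most $5\gamma$.
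\item If $r>\gamma^2d$, identify each corner $e\M_de$ with $\M_r$ and cut so that $\sigma$ ranges over a subset of $\Gamma_r(\cO')$ of $\rho_F$-diameter at most $\epsilon$. As $r^2\leq\frac12d^2$, this needs at most $\exp(\frac12(h_{F,\epsilon}+\eta)d^2)$ pieces.
\end{itemize}

Let $\pi$ and $\pi'$ lie in the same final piece. The projections $e$ and $e'$ have equal rank, so there is a unitary $W$ with $We'W^*=e$ and $\norm{W-1}_2\leq\sqrt2\norm{e-e'}_2\leq8\gamma$. Conjugation by $W$ takes $(1-e')\pi_0(g)(1-e')$ to within $16\gamma$ of $(1-e)\pi_0(g)(1-e)$. If $r>\gamma^2d$, a further conjugation inside the corner $e$ brings $W\sigma'W^*$ to within $\sqrt{r/d}\,\epsilon$ of $\sigma$ on $F$, in the $2$-norm of $\M_d$. If $r\leq\gamma^2d$, these two are already within $2\gamma$. Together with (2), this gives
\[
\rho_F(\pi,\pi')\leq20\gamma+\big(\tfrac14+\gamma\big)^{1/2}\epsilon\leq\epsilon.
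\]
Counting the pieces and letting $\eta\to0$ yields $h_{F,\epsilon}\leq\beta+\frac12h_{F,\epsilon}$. Since $h_{F,\epsilon}$ is finite, $h_{F,\epsilon}\leq2\beta$.
\end{proof}

\section{Measure Equivalence}
\label{sec:ME}

If $x$ is sampled from an almost conjugation-invariant measure, then $gx=yg$ where $y$ has almost the same law as $x$. Under measure equivalence the factor $g$ on the right is replaced by a bounded random element. This motivates the following definition.

\begin{defn}
\label{defn:coarse}
A group $G$ is \emph{coarsely inner amenable} if there are finitely supported probability measures $\nu_j$ on $G$ with $\max_x\nu_j(x)\to0$ and the following property. For every $g\in G$ and $\delta>0$ there is a finite set $C\subseteq G$ such that, for all large $j$, some random pair $(x,y)$ with both marginals equal to $\nu_j$ satisfies
\[
\bP(y^{-1}gx\in C)\geq1-\delta.
\]
\end{defn}

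By using maximal couplings, we may allow an error tending to $0$ in total variation in each marginal. For the same reason it suffices to find countably supported $\nu_j$.

\begin{prop}
\label{prop:ME}
If $G$ is measure equivalent to an inner amenable group $\Lambda$, then $G$ is coarsely inner amenable.
\end{prop}
\begin{proof}
By definition there is a measure space $(\Omega,\mu)$ with commuting free measure-preserving actions of $G$ on the left and of $\Lambda$ on the right, having fundamental domains $Y$ and $X$ respectively of finite measure. Normalize so that $\mu(X)=1$. Define $p:\Omega\to G$ by $\omega\in p(\omega)Y$, so that $p(g\omega)=gp(\omega)$. For $g\in G$ and $\omega\in X$, write $g\omega=(g\cdot\omega)\alpha(g,\omega)$ with $g\cdot\omega\in X$ and $\alpha(g,\omega)\in\Lambda$. The map $\omega\mapsto g\cdot\omega$ preserves $\mu|_X$.

Let $\theta_j$ witness the inner amenability of $\Lambda$. Sample $(\omega,s)$ from $\mu|_X\otimes\theta_j$ and let $\nu_j$ be the law of $x=p(\omega s)$. As the sets $Xs$ are disjoint,
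\[
\nu_j(z)=\sum_{s\in\Lambda}\theta_j(s)\,\mu(Xs\cap zY)\leq\mu(Y)\max_s\theta_j(s)
\]
for all $z\in G$. Hence $\max_z\nu_j(z)\to0$.

Fix $g\in G$ and $\delta>0$. Let $a=\alpha(g,\omega)$, $\omega'=g\cdot\omega$, $s'=asa^{-1}$, and $y=p(\omega's')$. By dominated convergence, the total variation distance between the law of $(\omega',s')$ and $\mu|_X\otimes\theta_j$ tends to $0$. So the law of $y$ is asymptotically $\nu_j$. Since $g\omega s=\omega's'a$, we have
\[
y^{-1}gx=w_a(\omega's'),\qquad\text{where }w_a(\zeta)=p(\zeta)^{-1}p(\zeta a).
\]
Each function $w_a$ is $G$-invariant.

Choose finite sets $\Lambda_0\subseteq\Lambda$ and $G_0\subseteq G$ with $\bP(a\notin\Lambda_0)<\delta$ and $\mu(X\setminus G_0Y)<\delta$. Then choose a finite set $C\subseteq G$ such that the $G$-invariant set
\[
N=\{\zeta\in\Omega\mid w_b(\zeta)\notin C\text{ for some }b\in\Lambda_0\}
\]
satisfies $|G_0|\,\mu(N\cap Y)<\delta$. None of these choices depends on $j$. For every $t\in\Lambda$ the set $Yt$ is another fundamental domain for $G$, so $\mu(Nt^{-1}\cap Y)=\mu(N\cap Y)$. Hence $\mu(X\cap Nt^{-1})<2\delta$ for every $t$. It follows that $\bP(y^{-1}gx\notin C)\leq3\delta+o(1)$ as $j\to\infty$, which completes the proof.
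\end{proof}

\begin{thm}
\label{thm:coarse}
If $G$ is ICC and coarsely inner amenable, then $L(G)$ is strongly 1-bounded.
\end{thm}
\begin{proof}
We may assume that $G$ is non-amenable. Let $g_1,\ldots,g_n$ be as in \eqref{eq:kesten} and let $\gamma=10^{-3}$. Choose a finite set $C_0$ that works in Definition \ref{defn:coarse} for every $g_i$ with $\delta=\gamma^2$. Put
\[
D=C_0\cup\{g_1,\ldots,g_n\}\qquad\text{and}\qquad\beta=2|D|\log(1+4/\gamma).
\]
By Theorem \ref{thm:scale}, it suffices to prove that $h_{S,1/2}\leq\beta$ for every finite set $S\subseteq G$.

Fix $S$, an integer $k$, and $\eta>0$. Choose a finite set $C$ that works for every $g\in S$ with $\delta=\frac12$. Then choose $\nu=\nu_j$ with $j$ so large that all of these couplings exist and $4|C|\max_x\nu(x)\leq\frac1k$. Finally, let $\cO$ be small. By Lemma \ref{lem:cut}, we can cut $\Gamma_d(\cO)$ into at most $e^{\beta d^2}$ pieces of $\norm{\cdot}_D$-diameter at most $\gamma$. Fix one piece and an element $\pi_0$ of it.

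\emph{Step 1: locating $\pi$ on the support of $\nu$.} To $\pi$ associate the unit vector $X_\pi\in L^2(\nu;\M_d)$ given by $X_\pi(x)=\pi(x)$. Let $(x_i,y_i)$ be the coupling for $g_i$ and let $c_i=y_i^{-1}g_ix_i$. Define an operator on $L^2(\nu;\M_d)$ by
\[
(TX)(y)=\frac1n\sum_{i=1}^n\bE\big[1_{\{c_i\in C_0\}}\,\pi_0(g_i)X(x_i)\pi_0(c_i)^*\ \big|\ y_i=y\big].
\]
This has the form considered in Lemma \ref{lem:gap}, with $b_{i,c}$ acting on $L^2(\nu)$ by
\[
(b_{i,c}f)(y)=\bE[1_{\{c_i=c\}}f(x_i)\mid y_i=y].
\]
Both marginals of the coupling are $\nu$, so Jensen's inequality shows that $\sum_{c\in C_0}\lambda(c)\otimes b_{i,c}$ is a contraction.

Let $\pi$ be in our piece. Since $y_i=g_ix_ic_i^{-1}$ and $\norm{\pi-\pi_0}_D\leq\gamma$, on the event $\{c_i\in C_0\}$ we have
\[
\norm{\pi(y_i)-\pi_0(g_i)\pi(x_i)\pi_0(c_i)^*}_2\leq3\gamma.
\]
The complementary event has probability at most $\gamma^2$. Thus $\norm{X_\pi-TX_\pi}\leq4\gamma$. By Lemmas \ref{lem:gap} and \ref{lem:cut}, we can cut our piece into at most $(1+4/\gamma)^{2\eta d^2}$ pieces on which $X_\pi$ varies by at most $17\gamma$. Fix one of these and an element $\pi_1$ of it.

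\emph{Step 2: locating $\pi$ on $S$.} Fix $g\in S$, let $(x,y)$ be its coupling, and let $c=y^{-1}gx$. For $\pi$ in our piece, the random variable
\[
\Delta_\pi=\norm{\pi(x)-\pi_1(x)}_2+\norm{\pi(y)-\pi_1(y)}_2
\]
has expectation at most $34\gamma$. The elements $z\in C$ with $\bP(c=z)\geq\frac1{4|C|}$ have total probability at least $\frac14$. So one of them satisfies $\bE[\Delta_\pi\mid c=z]\leq136\gamma$. This element depends on $\pi$ and $g$, but after cutting into at most $|C|^{|S|}$ further pieces we may assume that it depends only on $g$.

On the event $\{c=z\}$ we have $g=yzx^{-1}$, and so $\norm{\pi(g)-\pi(y)\pi(z)\pi(x)^*}_2\leq\gamma$. Averaging over this event gives
\[
\norm{\pi(g)-T_g\pi(z)}_2\leq137\gamma,
\qquad\text{where }T_g=\bE\big[L(\pi_1(y))R(\pi_1(x)^*)\ \big|\ c=z\big].
\]
The conditional law of $x$ has atoms of size at most $4|C|\max\nu\leq\frac1k$. By Lemma \ref{lem:lowrank}, $\pi(g)$ lies within $138\gamma$ of a subspace of dimension at most $\frac{2d^2}{k\gamma^2}$ that does not depend on $\pi$. By Lemma \ref{lem:cut}, we can cut once more so that $\pi(g)$ varies by at most $277\gamma<\frac12$ for each $g\in S$.

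Counting all of the pieces, we obtain
\[
h_{S,1/2}\leq\beta+\Big(2\eta+\frac{4|S|}{k\gamma^2}\Big)\log\Big(1+\frac4\gamma\Big).
\]
Letting $\eta\to0$ and $k\to\infty$ completes the proof.
\end{proof}

Proposition \ref{prop:ME} and Theorem \ref{thm:coarse} together give the following.

\begin{cor}
\label{cor:ME}
If an ICC group $G$ is measure equivalent to an inner amenable group, then $L(G)$ is strongly 1-bounded.
\end{cor}

\section{Open Questions}
\label{sec:Ques}

We end with some questions that the arguments above do not answer. The bound in Theorem \ref{thm:coarse} comes from the cost of locating a microstate on the set $D$, and we do not know how to avoid this cost.

\begin{ques}
Does $h(L(G))\leq0$ hold for every group that is measure equivalent to an inner amenable group?
\end{ques}

A limit of the measures in Definition \ref{defn:coarse} is a left-invariant state on the right-invariant part of $\ell^\infty(G)/c_0(G)$. Hence coarsely inner amenable groups are not properly proximal in the sense of \cite{BIP2021}.

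\begin{ques}
If an ICC group $G$ is not properly proximal, must $L(G)$ be strongly 1-bounded?
\end{ques}

Our proof needs the set $C_0$ to be chosen before the set $S$, and the failure of proper proximality does not appear to provide this uniformity. Since proper proximality is invariant under measure equivalence \cite{IPR2024}, one may also ask the following.

\begin{ques}
Is strong 1-boundedness of $L(G)$ invariant under measure equivalence of Connes-embeddable ICC groups?
\end{ques}

Finally, \cite{HK2026} also formulates a conjecture for inner amenable C$^*$-probability spaces. The proof of Theorem \ref{thm:inner} uses the group structure in both of its cases, and we make no claim about that conjecture.

\end{document}
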